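# Non-Structural Subtype Entailment Is Decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that entailment between non-structural subtype constraints is decidable for types built from $\bot$, $\top$, base types, and one constructor of arbitrary arity and variance. The result holds for finite, regular, and infinite types, and answers a question open since 1996 (Problem 16 of the TLCA list). An entailment is refuted along a path, and the refuting paths need not form a regular language. We describe paths by expressions that compose substitutions, and show that these expressions are *finite-aspect checkable* in the sense of Krogmeier and Madhusudan. The main step is to prove that an alphabet of computable size suffices at every level of an expression. The resulting meta-theorem on words with repeated suffixes also decides universality for the cap expressions of Niehren and Priesnitz.

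## 1 Introduction

We study the entailment problem for subtype constraints. Type inference in the presence of subtyping produces sets of inequalities between type expressions. To simplify such a set, or to compare it with a declared signature, one needs to know which inequalities follow from it [Pot96, TS96]. A set $C$ *entails* $t_1\le t_2$ if every solution of $C$ satisfies $t_1\le t_2$.

**Non-Structural Subtyping.** In the order of Amadio and Cardelli [AC93] there is a least type $\bot$ and a greatest type $\top$, so types of different shapes can be comparable. Satisfiability of constraints is decidable in polynomial time [PWO97]. Entailment was raised by Pottier [Pot96] and by Trifonov and Smith [TS96], and was proved PSPACE-hard by Henglein and Rehof [HR98]. To our knowledge its decidability has remained open, even for types built from $\bot$, $\top$, and a single binary constructor [NP03, TLCA].

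**Finite Aspects.** Our approach comes from work on learning symbolic expressions. Krogmeier and Madhusudan [KM23] consider evaluators that check an expression against a fixed structure while remembering one of finitely many *aspects*. The set of aspects may depend on the structure but not on the expression. Such an evaluator is a tree automaton, so an emptiness test decides whether any expression passes the check.

We treat the search for a counterexample to an entailment as a problem of this kind. The fixed structure is a finite monoid computed from the constraints, and the object sought is a path along which the two types disagree. The path cannot be checked letter by letter with finite memory, because its suffixes must be compared with its earlier factors. We show that a compressed description of the path can be checked with finite memory.

**Contributions.** We prove that the following problems are decidable:

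- *Avoiding repeated suffixes*: whether a regular language contains a word in which no suffix has an earlier occurrence of a forbidden kind, where the forbidden kinds are specified by regular languages (Theorem 1).
- *Non-structural subtype entailment* with one non-nullary constructor, such as $\to$ or $\times$, over finite, regular, or arbitrary types (Theorem 2).
- *Universality of cap expressions*, without the restrictions imposed in [NP03] (Theorem 3).

The first result is the meta-theorem from which the other two follow. Our procedures have non-elementary complexity, and we do not treat signatures with two distinct non-nullary constructors.

**Organization.** Section 2 states the entailment problem and explains the difficulty. Section 3 collects background on words and monoids. Section 4 proves the meta-theorem, which Sections 5 and 6 apply to subtyping and to cap expressions. Section 7 discusses related work and Section 8 concludes.

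## 2 Motivating Problem: Refuting an Entailment

### 2.1 Separating Types with Paths

The *labels* are $\bot$, $\top$, a constructor $f$ of arity $r\ge1$, and finitely many base types, possibly none. They form a lattice in which $\bot$ is least, $\top$ is greatest, and the other labels are pairwise incomparable.

Each argument $i$ of $f$ has a polarity $\mathrm{pol}(i)\in\{+,-\}$. For function types, $r=2$ and the polarities are $-$ and $+$. The polarity of a *path* $\pi\in\{1,\dots,r\}^*$ is the product of the polarities of its letters. For any relation $\le$, we write $\le^+$ for the relation and $\le^-$ for its converse.

A *type* is a labelled tree in which nodes labelled $f$ have $r$ children and all other nodes are leaves. It is *regular* if it has finitely many distinct subtrees. Following [KPS95], we put $T\le T'$ if
$$T(\pi)\le^{\mathrm{pol}(\pi)}T'(\pi)\quad\text{for every path $\pi$ belonging to both trees.}$$
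This is a partial order, and $f(T_1,\dots,T_r)\le f(T'_1,\dots,T'_r)$ holds exactly when $T_i\le^{\mathrm{pol}(i)}T'_i$ for all $i$. *Terms* are finite expressions built from labels and variables. Let $\mathbb D$ be the set of finite types, of regular types, or of all types.

**Problem (Non-Structural Subtype Entailment).** Given a finite set $C$ of inequalities between terms, and terms $t_1,t_2$, decide whether every solution of $C$ in $\mathbb D$ satisfies $t_1\le t_2$.

For a polarity $p$, path $\rho$, and label $b$, define a finite type $P^p(\rho,b)$ as follows. It has label $f$ at the proper prefixes of $\rho$ and label $b$ at $\rho$. Each of its remaining nodes $\tau$ has label $\bot$ if $\mathrm{pol}(\tau)=p$, and label $\top$ otherwise. These remaining nodes never violate an inequality that has $P^+$ on the left or $P^-$ on the right. This gives two facts.

- **(P1)** If $T(\rho)=b$, then $P^+(\rho,b)\le T\le P^-(\rho,b)$.
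- **(P2)** The inequality $P^+(\rho,b)\le P^-(\rho',b')$ fails exactly when some $\tau\in\{\rho,\rho'\}$ is a prefix of both paths and the labels of the two types at $\tau$ violate $\le^{\mathrm{pol}(\tau)}$.

Call $\pi$ a *witness for the labels $c,d$* if $c\not\le^{\mathrm{pol}(\pi)}d$ and the constraints
$$C[\pi,c,d]\;=\;C\cup\{\,P^+(\pi,c)\le t_1,\;\; t_2\le P^-(\pi,d)\,\}$$
have a solution in $\mathbb D$.

*The entailment fails if and only if some pair of labels has a witness.* Indeed, a solution that violates $t_1\le t_2$ does so at some path, which is a witness by (P1). Conversely, if $\pi$ is a witness, then no solution of $C[\pi,c,d]$ satisfies $t_1\le t_2$, by (P2) and transitivity.

Witnesses need not form a regular language. Let $f$ be binary and covariant, let $C=\{X\le f(X,Y)\}$, and consider the query $X\le Y$ with $c=\top$ and $d=f$. For $\pi=1^k2\,1^l2$, the constraints $C[\pi,c,d]$ imply
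$$P^+(1^l2,\top)\le Y\le P^-(\pi,f).$$
By (P2) this is contradictory exactly when the suffix $1^l2$ is also a prefix of $\pi$. Lemma 8 will show that there is no other obstruction, so $\pi$ is a witness exactly when $k\neq l$. Niehren and Priesnitz [NP03] identified such repetitions as the source of the difficulty.

### 2.2 Describing Paths with Expressions

Reverse the path, so that the repetitions concern prefixes. Every occurrence of a nonempty prefix starts with the first letter of the word. We therefore cut the word after each occurrence of that letter, as in
$$abaababa\;=\;a\cdot ba\cdot a\cdot ba\cdot ba\;=\;a\cdot\sigma(ABAA),\qquad \sigma(A)=ba,\quad\sigma(B)=a.$$
Conditions on repeated prefixes of the original word become conditions of the same form on the shorter word $ABAA$. Repeating the step describes the word by a sequence of substitutions.

An evaluator can read this sequence while remembering only the current conditions. However, each step may enlarge the alphabet, so there could be infinitely many conditions to remember. Most of our work goes into removing this obstacle:

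> *A bounded alphabet at every level* $\;\Longrightarrow\;$ *finitely many aspects* $\;\Longrightarrow\;$ *decidable entailment*

## 3 Preliminaries

### 3.1 Words and Aligned Positions

For a word $x=x_1\cdots x_n$, let $x[i..j]=x_i\cdots x_j$, which is the empty word $\varepsilon$ if $j<i$. Positions $i,j$ are *aligned*, written $i\prec j$, if $i<j$ and $x[1..i-1]$ is a suffix of $x[1..j-1]$. We write $i\preceq j$ if $i\prec j$ or $i=j$. The following facts are immediate.

- **(A1)** We have $1\prec j$ for every $j>1$. Moreover, $i+1\prec j+1$ if and only if $i\prec j$ and $x_i=x_j$.
- **(A2)** The relation $\prec$ is transitive. If $k\prec j$, $i\prec j$, and $k<i$, then $k\prec i$.

Thus $\prec$ is the ancestor relation of a tree with root $1$. It is the tree of failure links used in string matching [KMP77].

A position $i$ is *fresh* if no $k\prec i$ has $x_k=x_i$. Equivalently, no nonempty proper prefix of $x[1..i]$ is a suffix of it. In that case two distinct occurrences of $x[1..i]$ cannot overlap.

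### 3.2 Monoids and Views

Throughout, $M$ is a finite monoid with at least two elements in which $M\setminus\{1\}$ is closed under multiplication. A *valuation* of an alphabet $\Gamma$ is a map $h:\Gamma\to M\setminus\{1\}$, extended multiplicatively to words. Thus $h(x)=1$ only for $x=\varepsilon$.

Given finitely many regular languages, one can compute $M$ and $h$ that *recognize* each of them, meaning that $L=h^{-1}(h(L))$. Take the product of their transition monoids and adjoin a new identity.

We use the standard stability property of finite monoids.

- **(S)** If $e\in gM$ and $g\in MeM$, then $g\in eM$.

To see this, write $e=gm$ and $g=\lambda e\mu$. Then $g=\lambda^Ng(m\mu)^N$ for every $N\geq 1$. Choosing $N$ with $(m\mu)^N$ idempotent gives $g=g(m\mu)^N\in eM$.

The *view* of a position $i$ of $x$, and the view of an aligned pair $i\prec j$, are respectively
$$\big(h(x[1..i-1]),\ x_i,\ h(x[i+1..n])\big),$$
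$$\big(h(x[1..i-1]),\ x_i,\ h(x[i+1..j-1]),\ x_j,\ h(x[j+1..n])\big).$$
The *profile* $\mathrm{prof}(x)$ is the set of all these views.

A *specification* over $\Gamma$ is a pair $\mathcal S=(h,V)$, where $h$ is a valuation and
$$V\subseteq(M\times\Gamma\times M)\cup(M\times\Gamma\times M\times\Gamma\times M).$$
A word *satisfies* $\mathcal S$ if it is nonempty and its profile under $h$ is contained in $V$.

### 3.3 Finite-Aspect Checkable Languages

A language of expressions with Boolean semantics is *finite-aspect checkable* [KM23] if, from any structure, one can compute a tree automaton accepting the expressions that are true in it. Existence of such an expression is then decidable by an emptiness test. Our syntax trees will be unary, so this test is reachability in a finite graph.

## 4 Meta-Theorem for Repeated Suffixes

We first show that few letters suffice to satisfy a specification (Section 4.1). We then define the expression language (Section 4.2), write its evaluator (Section 4.3), and derive the meta-theorem (Section 4.4).

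### 4.1 Bounding the Alphabet

Fix a finite alphabet of any size and a valuation $h$. By Ramsey's theorem, we can compute a number $D$ such that every colouring of the pairs from a $D$-element set with $|M|^3\,2^{|M|^2}$ colours has a monochromatic subset of size four. Note that $D$ does not depend on the alphabet.

**Lemma 1.** *For every nonempty word there is a word $x$ of the same length, with profile contained in that of the given word, in which every $\prec$-chain of fresh positions has at most $D$ elements.*

*Proof.* Among the words of the given length $n$ whose profile is contained in the given one, choose $x$ with the fewest aligned pairs. Suppose it has fresh positions $i_1\prec\dots\prec i_{D+1}$. We construct a word with fewer aligned pairs and no new views.

*Choosing two similar positions.* Put $u_t=x[1..i_t]$. A *repeat of $i_t$* is a position $j$ with $i_t\prec j$ and $x_j=x_{i_t}$. It is the end of a later occurrence of $u_t$. Since $i_t$ is fresh, it determines a factorization $x=u_t\,y\,u_t\,z$ with $|u_tyu_t|=j$. Let $Y_t$ be the set of pairs $(h(y),h(z))$ obtained from all repeats of $i_t$.

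Colour each pair $s<t\le D$ by
$$\big(h(x[i_s+1..i_t]),\ \ h(x[1..i_t-1]),\ \ h(x_{i_t}),\ \ Y_t\big),$$
and take a monochromatic set $q<q'<s<t$. The first component $e$ of its colour satisfies $ee=e$. Comparing the pairs $(q',s)$ and $(s,t)$ gives
$$h(x[1..i_s-1])=h(x[1..i_t-1])=:v,\qquad h(x_{i_s})=h(x_{i_t}),\qquad Y_s=Y_t.$$
Also $v\in MeM$, because $x[i_q+1..i_{q'}]$ is a factor of $x[1..i_s-1]$.

We claim that for each repeat $j$ of $i_s$ there is a repeat $j'$ of $i_t$ with
$$h(x[i_s+1..j-1])=h(x[i_s+1..j'-1]),\qquad h(x[j+1..n])=h(x[j'+1..n]).\tag{1}$$
Let $(h(y),h(z))$ be the pair obtained from $j$, and choose $j'$ giving the same pair. The second equation then holds. The two sides of the first are $g:=h(y)v$ and $eg$.

The words $x[i_s+1..j-1]$ and $x[i_s+1..i_t]$ have values $g$ and $e$, and one of them is a prefix of the other. Hence $g\in eM$ or $e\in gM$. Since $g\in MeM$, property (S) gives $g\in eM$ in both cases. So $eg=g$, which proves (1).

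*The new word.* Let $c=x_{i_t}$. Obtain $\tilde x$ from $x$ by writing $c$ at every repeat of $i_s$. This preserves the value of every letter and changes no position up to $i_s$. Since $i_t$ is fresh,
$$x_k\ne c\quad\text{for all }k\preceq i_s.\tag{2}$$
In the rest of the proof, $\prec$ and the word "repeat" refer to $x$.

*Aligned pairs.* Let $(k,j)$ be aligned in $\tilde x$, and put $d=j-k$. We show by induction on $l=1,\dots,k$ that
$$l\le i_s\quad\text{and}\quad l\prec d+l.$$
This holds for $l=1$. Assume it for some $l<k$. Then $\tilde x_{d+l}=\tilde x_l=x_l$.

If $d+l$ were a repeat of $i_s$, then $x_l=c$, and $l\preceq i_s$ by (A2). This contradicts (2). So $d+l$ is not a repeat of $i_s$, and therefore $x_{d+l}=x_l$. Now (A1) gives $l+1\prec d+l+1$. Moreover $l\ne i_s$, since otherwise $d+l$ would be a repeat. This completes the induction.

Taking $l=k$ gives $k\le i_s$ and $k\prec j$. So every aligned pair of $\tilde x$ is aligned in $x$. The pair $(i_t,i_{D+1})$ is aligned in $x$ but not in $\tilde x$, because $i_t>i_s$.

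*Views.* A view of $\tilde x$ at unchanged positions is the corresponding view of $x$. The first position of an aligned pair of $\tilde x$ is always unchanged.

Let $j$ be a changed position, and take $j'$ as in (1). Then $x_{j'}=c$, so the view of $j$ in $\tilde x$ is the view of $j'$ in $x$. If $(k,j)$ is aligned in $\tilde x$, then $k\preceq i_s\prec i_t\prec j'$. By (1), the view of $(k,j)$ in $\tilde x$ is the view of $(k,j')$ in $x$.

Thus $\mathrm{prof}(\tilde x)\subseteq\mathrm{prof}(x)$, contradicting the choice of $x$. ∎

The fresh positions now form a tree of bounded depth. We fold this tree by the argument that bounds the cores of structures of bounded tree-depth [NO06]. Define
$$\Lambda=|M|\cdot2^{D|M|^2+D^2|M|^3},\qquad N_D=\Lambda,\qquad N_d=\Lambda\cdot2^{N_{d+1}}\ \ (1\le d<D),\qquad K=N_1^{\,D}.$$

**Lemma 2.** *For every nonempty word $x$ there is a word $\tilde x$ of the same length that uses at most $K$ distinct letters and has $\mathrm{prof}(\tilde x)\subseteq\mathrm{prof}(x)$.*

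*Proof.* By Lemma 1, we may assume that the fresh positions of $x$, ordered by $\prec$, form a tree whose depths lie in $\{1,\dots,D\}$.

For a position $j$, let $\mathrm{src}(j)$ be the least $k\preceq j$ with $x_k=x_j$. This position is fresh. If $i\prec j$, then (A2) shows that $\mathrm{src}(i)$ and $\mathrm{src}(j)$ are comparable, and that they are equal exactly when $x_i=x_j$.

A *fact* is obtained from the view of a position or an aligned pair by replacing each displayed letter $x_j$ with $\mathrm{src}(j)$. Replacing each position $k$ in a fact with $x_k$ recovers a view of $x$.

The *tag* of a fresh position $k$ consists of $h(x_k)$ and the set of facts whose deepest position is $k$, with every position replaced by its depth. There are at most $\Lambda$ tags. The *shape* of $k$ consists of its tag and the set of shapes of its children. At depth $d$ there are at most $N_d$ shapes.

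At every node, select one child of each shape that occurs among its children. Define a map $\varphi$ from the root downwards. Put $\varphi(1)=1$. If $k$ has parent $k'$, let $\varphi(k)$ be the selected child of $\varphi(k')$ that has the shape of $k$.

Inductively, $\varphi$ is well defined and preserves shapes, depths, and parents. It therefore preserves tags and the ancestor at each depth, and so maps facts to facts. Every node in its image is reached from the root through selected children, so the image has at most $K$ elements.

Put $\tilde x_j=x_{\varphi(\mathrm{src}(j))}$. Then $h(\tilde x_j)=h(x_j)$. Consider $i\prec j$ in $x$. If $x_i=x_j$, the sources coincide and $\tilde x_i=\tilde x_j$. Otherwise the sources are distinct comparable fresh positions. Their images are then also distinct, comparable, and fresh, so $\tilde x_i\ne\tilde x_j$.

By (A1) and induction, $x$ and $\tilde x$ have the same aligned pairs. Each view of $\tilde x$ is thus obtained by applying $\varphi$ to a fact and replacing positions with their letters. Hence it is a view of $x$. ∎

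### 4.2 Syntax and Semantics of Substitution Expressions

Fix a finite alphabet $\Gamma$ with $|\Gamma|\ge K$, and put
$$B=(1+|\Gamma|\,|M|^2)^{|\Gamma|}.$$
For $a\in\Gamma$, an *$a$-block* is a nonempty word over $\Gamma$ in which $a$ occurs, if at all, only as the last letter. It is *complete* if it ends in $a$. A *rule* is a pair $(a,\sigma)$, where $\sigma$ is an injective map from $\Gamma$ to the $a$-blocks of length at most $B$. There are finitely many rules. Expressions are given by
$$E\;::=\;a\;\mid\;(a,\sigma)(E).$$

The expression $a$ denotes the one-letter word $a$. Suppose $E$ denotes $y=y_1\cdots y_m$, and $\sigma(y_k)$ is complete for all $k<m$. Then $(a,\sigma)(E)$ denotes
$$a\,\sigma(y)=a\,\sigma(y_1)\cdots\sigma(y_m).$$
In all other cases it denotes nothing. An expression *satisfies* a specification if it denotes a word that does.

### 4.3 A Program for Evaluating Substitution Expressions

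Let $\mathcal S=(h,V)$ be a specification over $\Gamma$. Let $\sigma$ be an injective map from any finite alphabet $\Gamma'$ to $a$-blocks of any length. Define the specification $\mathrm{pull}(\mathcal S,a,\sigma)=(h',V')$ over $\Gamma'$ by $h'=h\circ\sigma$ and the following conditions.

A view $(\alpha,b,\gamma)$ belongs to $V'$ when:

1. $\sigma(b)$ is complete or $\gamma=1$;
2. $(1,\ a,\ \alpha h'(b)\gamma)\in V$;
3. for every factorization $\sigma(b)=ucv$ with $c$ a letter, $V$ contains
$$\big(h(a)\alpha h(u),\ c,\ h(v)\gamma\big)\quad\text{and}\quad\big(1,\ a,\ \alpha h(u),\ c,\ h(v)\gamma\big).$$

A view $(\alpha,b,\beta,b',\gamma)$ belongs to $V'$ when:

4. for all factorizations $\sigma(b)=ucv$ and $\sigma(b')=uc'v'$, with the same word $u$ and with letters $c,c'$, the set $V$ contains
$$\big(h(a)\alpha h(u),\ c,\ h(v)\beta h(u),\ c',\ h(v')\gamma\big).$$

**Lemma 3.** *A nonempty word $y$ satisfies $\mathrm{pull}(\mathcal S,a,\sigma)$ if and only if $\sigma(y_k)$ is complete for all $k<|y|$ and $a\,\sigma(y)$ satisfies $\mathcal S$.*

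*Proof.* Only the last position of $y$ has $\gamma=1$, so condition 1 expresses the completeness requirement. Assume this requirement and put $x=a\,\sigma(y)$.

Name each position of $x$ after the first by $(k,u)$, where it lies in the $k$-th block and $u$ is the part of that block before it. We claim that
$$(k,u)\prec(l,u')\text{ in }x\quad\Longleftrightarrow\quad k\prec l\text{ in }y\ \text{ and }\ u=u'.\tag{3}$$

The prefix before $(k,u)$ is $a\,\sigma(y_1\cdots y_{k-1})\,u$. It contains exactly $k$ occurrences of $a$, namely its first letter and the ends of its $k-1$ full blocks. Suppose it is a proper suffix of $a\,\sigma(y_1\cdots y_{l-1})\,u'$. Then $k<l$. Matching occurrences of $a$ from the right gives $u=u'$ and $\sigma(y_{k-i})=\sigma(y_{l-i})$ for $1\le i<k$. Since $\sigma$ is injective, $k\prec l$.

Conversely, let $k\prec l$. Then $\sigma(y_1\cdots y_{k-1})$ is a suffix of $\sigma(y_1\cdots y_{l-1})$. It is preceded there by the complete block $\sigma(y_{l-k})$, and hence by $a$. This proves (3).

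As its argument ranges over the views of $y$, condition 2 checks the view of the first position of $x$. Condition 3 checks the views of all other positions and of all pairs $1\prec j$. By (3), condition 4 checks exactly the views of the remaining aligned pairs. ∎

The evaluator is the following program, written in the style of [KM23]. Its state is a specification $\mathcal S=(h,V)$ over $\Gamma$, and $n$ points into the syntax tree.

```
Check(S, n) = match n.label with
    a       ->  (1, a, 1) ∈ V
    (a, σ)  ->  Check(pull(S, a, σ), n.child)
```

**Lemma 4.** *For fixed $M$ and $\Gamma$, substitution expressions are finite-aspect checkable over specifications.*

*Proof.* By Lemma 3 and induction, the program accepts exactly the expressions satisfying $\mathcal S$. There are finitely many specifications over $M$ and $\Gamma$, and $\mathrm{pull}$ is computable. The program is therefore a computable tree automaton whose states are these specifications. ∎

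### 4.4 Meta-Theorem

It remains to show that a satisfiable specification is satisfied by an expression. We first bound the lengths of blocks.

**Lemma 5.** *Let $\mathcal S$ be a specification over $\Gamma$, and let $\sigma$ be an injective map from $\Gamma$ to $a$-blocks. There is a rule $(a,\tilde\sigma)$ such that every word satisfying $\mathrm{pull}(\mathcal S,a,\sigma)$ satisfies $\mathrm{pull}(\mathcal S,a,\tilde\sigma)$.*

*Proof.* Order $\Gamma$ arbitrarily. The *signature* of an offset $t\ge0$ records which letters $b$ have $|\sigma(b)|>t$. For each such $b$ it also records:

- the value of the prefix of $\sigma(b)$ of length $t$;
- the value of the remaining suffix;
- the least $b'$ with $|\sigma(b')|>t$ whose block has the same prefix of length $t$.

There are at most $B$ signatures. If some block is longer than $B$, choose $0\le t<t'\le B$ with equal signatures. Every block longer than $t$ is then longer than $t'$. Delete positions $t+1,\dots,t'$ from all these blocks, obtaining $\tilde\sigma$.

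Every block keeps its value and its last letter. Two shortened blocks that agree on their first $t$ letters had the same factor deleted. Also, shortened blocks are still longer than $t$, while the other blocks are not. Hence $\tilde\sigma$ is an injective map to $a$-blocks.

A factorization $\tilde\sigma(b)=\tilde uc\tilde v$ corresponds to a factorization $\sigma(b)=ucv$ at the original position of $c$. Equality of signatures gives $h(\tilde u)=h(u)$ and $h(\tilde v)=h(v)$.

If two such factorizations have the same $\tilde u$, they have the same $u$. For $|\tilde u|<t$ this holds because $u=\tilde u$. For $|\tilde u|\ge t$ it holds because the same factor was deleted from both blocks.

Thus every requirement in conditions 1–4 for $\tilde\sigma$ is also a requirement for $\sigma$. Repeat the deletion until all blocks have length at most $B$. ∎

**Lemma 6.** *If a word satisfies a specification $\mathcal S$ over $\Gamma$, then some substitution expression satisfies $\mathcal S$.*

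*Proof.* We use induction on the length of the word $x$, for all specifications at once. A word of length one is an expression.

Otherwise let $a=x_1$, and cut the rest of $x$ after each occurrence of $a$. Take the distinct blocks obtained as a new alphabet, and let $\sigma_0$ send each block to itself. Then $x=a\,\sigma_0(y)$ with $|y|<|x|$. By Lemma 3, $y$ satisfies $\mathrm{pull}(\mathcal S,a,\sigma_0)$.

By Lemma 2, this specification is also satisfied by a word $\tilde y$ of length $|y|$ with at most $K$ distinct letters. Rename these letters injectively into $\Gamma$. Assign further distinct $a$-blocks to the unused letters of $\Gamma$, obtaining an injective map $\sigma$ on $\Gamma$. Conditions 1–4 for a view involve only the blocks of the letters in that view. So $\tilde y$ satisfies $\mathrm{pull}(\mathcal S,a,\sigma)$.

By Lemma 5 we may assume that $(a,\sigma)$ is a rule. The induction hypothesis gives an expression $E$ satisfying $\mathrm{pull}(\mathcal S,a,\sigma)$. By Lemma 3, the expression $(a,\sigma)(E)$ satisfies $\mathcal S$. ∎

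Let $\mathcal F$ be a finite set of triples of regular languages over an alphabet $\Sigma$. A factorization $\pi=uvw$ is *forbidden* if $v\ne\varepsilon$, the word $w$ is a prefix of $vw$, and $(u,v,w)\in L_1\times L_2\times L_3$ for some $(L_1,L_2,L_3)\in\mathcal F$.

**Theorem 1 (Meta-Theorem).** *Given a regular language $R$ and a set $\mathcal F$ as above, it is decidable whether some $\pi\in R$ has no forbidden factorization. If such a word exists, one can be computed.*

*Proof.* Write $\overleftarrow{u}$ for the reversal of $u$, and let $\#$ be a new letter. Compute $M$ and $h$ recognizing $\overleftarrow R\#$ and, for each triple in $\mathcal F$, the languages $\overleftarrow{L_1}\#$, $\overleftarrow{L_2}$, and $\overleftarrow{L_3}$.

Let $x=\overleftarrow\pi\#$. Factorizations $\pi=uvw$ with $v\ne\varepsilon$ correspond to pairs of positions $i<j$ of $x$ through
$$x[1..i-1]=\overleftarrow w,\qquad x[i..j-1]=\overleftarrow v,\qquad x[j..|x|]=\overleftarrow u\#.$$
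Under this correspondence, $w$ is a prefix of $vw$ exactly when $i\prec j$.

Define a set $V$ of views over $\Sigma\cup\{\#\}$. It contains $(\alpha,a,\gamma)$ when $\alpha h(a)\gamma\in h(\overleftarrow R\#)$. It contains $(\alpha,a,\beta,b,\gamma)$ unless some triple in $\mathcal F$ has
$$\alpha\in h(\overleftarrow{L_3}),\qquad h(a)\beta\in h(\overleftarrow{L_2}),\qquad h(b)\gamma\in h(\overleftarrow{L_1}\#).$$

Extend the alphabet to a set $\Gamma$ of at least $K$ letters. Give the new letters arbitrary values in $M\setminus\{1\}$, and add no views. The words satisfying $(h,V)$ are exactly the words $\overleftarrow\pi\#$ where $\pi\in R$ has no forbidden factorization.

By Lemma 6, such a word exists if and only if some expression satisfies $(h,V)$. By Lemma 4, an emptiness test decides this and returns an expression when there is one. ∎

*Remark on Complexity.* The number of aspects is exponential in a polynomial in $|M|$ and $|\Gamma|$. The non-elementary cost comes from the bound $K$, which is a tower of exponentials of height about $D$.

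## 5 Non-Structural Subtyping

We return to the problem of Section 2 and show that witnesses are described by forbidden factorizations. For a covariant constructor, a characterization of this kind is due to Niehren and Priesnitz [NP03]. We give a direct proof that covers arbitrary variance and base types.

### 5.1 Solving Constraints along a Path

A *term graph* is a finite acyclic graph in which each node is a variable or has a label, called its *head*. Nodes with head $f$ have $r$ ordered children, and other nodes have none. A preorder $\sqsubseteq$ on its nodes is:

- *closed* if, whenever $m\sqsubseteq n$ and both have head $f$, their children satisfy $m_i\sqsubseteq^{\mathrm{pol}(i)}n_i$;
- *consistent* if, whenever $m\sqsubseteq n$ and both have heads, $\mathrm{head}(m)\le\mathrm{head}(n)$.

A *solution* assigns types to nodes, respecting heads and children and sending $\sqsubseteq$ to $\le$. The next construction is standard; compare [PWO97].

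**Lemma 7.** *A closed and consistent preorder has a computable solution $\eta$ in regular types.*

*Proof.* Consider pairs $(L,U)$ of sets of nodes with $m\sqsubseteq n$ for all $m\in L$ and $n\in U$. Let $\mathit{lo}$ be the join of the heads in $L$, and let $\mathit{hi}$ be the meet of the heads in $U$. Consistency gives $\mathit{lo}\le\mathit{hi}$.

Label the pair by $\mathit{hi}$ if $\mathit{lo}=f$, and by $\mathit{lo}$ otherwise. The label is $f$ only if both $L$ and $U$ contain a node with head $f$.

For a set $X$ of nodes, let $X_i$ consist of the $i$-th children of its members with head $f$. Write ${\downarrow}$ and ${\uparrow}$ for downward and upward closure. A pair labelled $f$ has as its $i$-th child
$$({\downarrow}L_i,{\uparrow}U_i)\ \text{ if }\mathrm{pol}(i)=+,\qquad({\downarrow}U_i,{\uparrow}L_i)\ \text{ if }\mathrm{pol}(i)=-.$$
These are pairs of the required kind because $\sqsubseteq$ is closed and transitive. Unfolding gives a regular type $T(L,U)$.

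Suppose $L\subseteq L'$ and $U\supseteq U'$. Then $\mathit{lo}\le\mathit{lo}'$ and $\mathit{hi}\le\mathit{hi}'$. If $\mathit{lo}\ne f$, the first label is $\mathit{lo}$ and the second is at least $\mathit{lo}'$. If $\mathit{lo}=f$, the first is $\mathit{hi}$ and the second is $\mathit{hi}'$ or $\top$. So the first label is at most the second. The two inclusions are preserved at positive children and reversed at negative ones. Hence $T(L,U)\le T(L',U')$.

Put $\eta(n)=T({\downarrow}n,{\uparrow}n)$. By the last paragraph, $\eta$ respects $\sqsubseteq$. If $n$ has head $b$, then $\mathit{lo}=\mathit{hi}=b$, so $\eta(n)$ has root label $b$. If $b=f$, closedness shows that the $i$-th child of the pair is $({\downarrow}n_i,{\uparrow}n_i)$. So $\eta$ is a solution. ∎

Let $N$ be the term graph of all subterms of $C$, $t_1$, and $t_2$. Let $\sqsubseteq$ be the least closed preorder on $N$ containing $C$. Every solution of $C$ respects $\sqsubseteq$.

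Fix labels $c,d$. For each path $u$, define a set $Z(u)$ of triples, each consisting of a term in $N$, a polarity, and a label:
$$\begin{aligned}
Z(\varepsilon)&=\{(n,+,c): t_1\sqsubseteq n\}\cup\{(n,-,d): n\sqsubseteq t_2\},\\
Z(ui)&=\{(n,\ p\cdot\mathrm{pol}(i),\ b):\ (f(n_1,\dots,n_r),p,b)\in Z(u)\text{ and }n_i\sqsubseteq^{p\cdot\mathrm{pol}(i)}n\}.
\end{aligned}$$
A deterministic finite automaton computes $Z(u)$ from $u$.

**Lemma 8.** *Suppose $C$ has a solution in $\mathbb D$. Then $C[\pi,c,d]$ has a solution in $\mathbb D$ if and only if the following hold.*

*(i) If $\pi=uw$, $(n,p,b)\in Z(u)$, and $n$ is not a variable, then the root label of $P^p(w,b)$ is $\le^p\mathrm{head}(n)$.*

*(ii) If $\pi=uw=u'w'$, $(n,+,b)\in Z(u)$, and $(n,-,b')\in Z(u')$, then $P^+(w,b)\le P^-(w',b')$.*

*Proof.* Let $\pi=uw$ and $(n,p,b)\in Z(u)$. Induction on $u$ shows that every solution of $C[\pi,c,d]$ satisfies $P^p(w,b)\le^p n$. Both conditions are therefore necessary. We now assume them and construct a solution.

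*Extending the graph.* Add a new node $\langle p,w,b\rangle$ for each polarity $p$, suffix $w$ of $\pi$, and label $b$. It represents $P^p(w,b)$, and its head is the root label of that type. Call it *positive* or *negative* according to $p$, and call $\langle+,\varepsilon,\bot\rangle$ and $\langle-,\varepsilon,\top\rangle$ *neutral*.

If the head is $f$, the $i$-th child is $\langle p\cdot\mathrm{pol}(i),w',b\rangle$ when $w=iw'$. Otherwise the $i$-th child is the neutral node of polarity $p\cdot\mathrm{pol}(i)$.

Extend $\sqsubseteq$ by equality on the new nodes and by the following pairs:

- $\langle p,w,b\rangle\sqsubseteq^p n$ for $n\in N$, if the new node is neutral, or if $\pi=uw$ and $(n,p,b)\in Z(u)$;
- $\langle+,w,b\rangle\sqsubseteq\langle-,w',b'\rangle$, if $P^+(w,b)\le P^-(w',b')$.

No other node lies below a positive node or above a negative node. So transitivity needs checking only for chains whose middle node is in $N$. If both ends are new, it follows from (ii) or neutrality. If one end is new, it follows from neutrality or from the fact that $(n,p,b)\in Z(u)$ and $n\sqsubseteq^pn'$ imply $(n',p,b)\in Z(u)$.

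The extension is closed. For a pair of the first kind, the child along $w$ is covered by the definition of $Z$, and the other children are neutral. For a pair of the second kind, closedness follows from the order on types.

The extension is consistent on $N$ because $C$ is satisfiable. It is consistent on pairs of the first kind by (i) or neutrality, and on pairs of the second kind by definition.

Lemma 7 gives a regular solution $\eta$. It sends each new node to the type that the node represents. Since $\langle+,\pi,c\rangle\sqsubseteq t_1$ and $t_2\sqsubseteq\langle-,\pi,d\rangle$, it solves $C[\pi,c,d]$.

*Finite types.* It remains to show that $\eta$ is finite if $C$ has a finite solution $\theta$. Fix $n\in N$, and let $(L_\tau,U_\tau)$ be the pair at path $\tau$ in $\eta(n)$.

By induction on $\tau$, the new nodes in $L_\tau$ are positive and those in $U_\tau$ are negative. Consequently, closing these sets downwards or upwards adds nothing on account of a new node. Members of $N$ in a child pair therefore arise only from members of $N$ in the parent pair. A second induction then shows that, when $\tau$ also belongs to $\theta(n)$, the subtree $\theta(n)|_\tau$ satisfies
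$$\theta(m)\le\theta(n)|_\tau\ \ \text{for }m\in L_\tau\cap N,\qquad \theta(n)|_\tau\le\theta(m')\ \ \text{for }m'\in U_\tau\cap N.$$

Suppose $\eta(n)$ has an infinite branch. The branch passes through a leaf $\tau$ of $\theta(n)$. The label of that leaf is not $f$, so one of $L_\tau,U_\tau$ contains no member of $N$ with head $f$. The sets derived from it further along the branch contain only new nodes, and their maximum height decreases at each step. Eventually one of them contains no node with head $f$, and the branch ends. This contradiction and König's lemma show that $\eta(n)$ is finite. ∎

The same argument without new nodes decides whether $C$ has a solution in $\mathbb D$. A regular or arbitrary solution exists exactly when $\sqsubseteq$ is consistent. A finite solution exists exactly when, in addition, the solution from Lemma 7 is finite.

### 5.2 Decidable Entailment

**Theorem 2.** *Non-structural subtype entailment is decidable for types built from $\bot$, $\top$, finitely many incomparable base types, and one constructor of arbitrary arity and variance. This holds over finite, regular, and arbitrary types. When the entailment fails, a refuting solution can be computed.*

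*Proof.* If $C$ has no solution in $\mathbb D$, the entailment holds. Otherwise we decide, for each pair of labels $c,d$, whether it has a witness. By Lemma 8, the witnesses are the paths $\pi$ that satisfy $c\not\le^{\mathrm{pol}(\pi)}d$, (i), and (ii).

Let $R$ consist of the paths satisfying $c\not\le^{\mathrm{pol}(\pi)}d$, condition (i), and the instances of (ii) with $u=u'$. Whether one of the latter two requirements fails at $\pi=uw$ depends only on $Z(u)$, on $\mathrm{pol}(w)$, and on whether $w$ is empty. So $R$ is effectively regular.

Each remaining instance of (ii) comes from a factorization $\pi=uvw$ with $v\ne\varepsilon$, together with triples $(n,-p,b')\in Z(u)$ and $(n,p,b)\in Z(uv)$. It requires
$$P^p(w,b)\le^pP^{-p}(vw,b').$$
By (P2), this fails exactly when $w$ is a prefix of $vw$ and $b\not\le^{p\cdot\mathrm{pol}(w)}f$.

Consider all sets $Z_1,Z_2$ of triples and all polarities $p'$ for which there are $(n,-p,b')\in Z_1$ and $(n,p,b)\in Z_2$ with $b\not\le^{p\cdot p'}f$. For each such choice, put into $\mathcal F$ the triple of regular languages
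$$\big(\{u:Z(u)=Z_1\},\quad\{v: v\text{ leads the automaton from }Z_1\text{ to }Z_2\},\quad\{w:\mathrm{pol}(w)=p'\}\big).$$

The witnesses for $c,d$ are exactly the words of $R$ with no forbidden factorization. Theorem 1 decides whether there is one. If there is, the construction in Lemma 8 turns it into a refuting solution. ∎

## 6 Cap Expressions

For a language $L$, let $L^\circ$ be the set of prefixes of words $v^k$ with $v\in L$ and $k\ge0$. A *cap expression* [NP03] denotes a finite union
$$A_1B_1^\circ\cup\dots\cup A_mB_m^\circ,$$
where the $A_i$ and $B_i$ are regular.

**Problem (Cap Universality).** Given a cap expression over $\Sigma$, decide whether it denotes $\Sigma^*$.

Niehren and Priesnitz showed that entailment for one covariant constructor is decidable if and only if universality is decidable for a restricted class of cap expressions. The meta-theorem handles the full class.

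**Theorem 3.** *It is decidable whether a regular language $R_0$ is contained in the language of a cap expression. In particular, cap universality is decidable.*

*Proof.* Write $\mathrm{pre}(B)$ for the regular language of prefixes of words in $B$. For $v\ne\varepsilon$, a word $w$ is a prefix of a power of $v$ exactly when it is a prefix of $vw$. Hence $\pi\in A_iB_i^\circ$ if and only if one of the following holds:

- $\pi\in A_i\,\mathrm{pre}(B_i)$;
- $\pi=uvw$, where $u\in A_i$, $v\in B_i\setminus\{\varepsilon\}$, and $w$ is a prefix of $vw$.

Apply Theorem 1 to $R=R_0\setminus\bigcup_iA_i\,\mathrm{pre}(B_i)$ and the triples $(A_i,B_i,\Sigma^*)$. It finds a word exactly when the containment fails. ∎

## 7 Related Work

*Subtype Entailment.* For structural subtyping over a lattice of base types, Henglein and Rehof showed that entailment is coNP-complete for finite types [HR97] and PSPACE-complete for recursive types [HR98]. In the non-structural setting, Niehren and Priesnitz decided a fragment in which $\bot$ and $\top$ do not occur in the constraints [NP99]. Su et al. proved the first-order theory undecidable, and decidable when constructors are unary [SAN+02]. The closest earlier work is the characterization by cap expressions [NP03], which isolates the word problem solved here. Dolan and Mycroft [DM17] work with a different, algebraically constructed lattice of types, which leaves the question for the tree order unanswered.

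*Finite Aspects and Learning.* Deciding the existence of an expression by turning its evaluator into an automaton is the method of Krogmeier and Madhusudan [KM22, KM23]. When their languages have variables or nonterminals, a bound on the number of names is part of the problem statement. The entailment problem comes with no expression language and no such bound. Lemmas 2 and 6 show that the language of Section 4.2, with a bounded supply of names, is sufficient.

*Combinatorics on Words.* Our complete blocks are return words, and passing to the word of blocks is derivation in the sense of Durand [Dur98]. Searching through a finite graph of compression steps is familiar from Jeż's algorithm for word equations [Jeż16] and from the description of solution sets by automata over substitutions [CDE16]. In those works the equation limits the number of letters that matter. Our conditions quantify universally over all aligned pairs, and identifying two letters may create new pairs. Lemma 1 addresses this difficulty, after which the folding argument of Nešetřil and Ossona de Mendez [NO06] applies.

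## 8 Conclusion

We proved that non-structural subtype entailment with one constructor is decidable. The refuting paths can be non-regular, but whenever one exists, one is denoted by an expression in a finite-aspect checkable language.

Two questions remain. The first is the complexity, which lies between PSPACE and our non-elementary bound. An elementary bound in Lemma 2 would make the procedure elementary. The second is entailment with several non-nullary constructors. There, two bounds can clash in the middle of a path, so repetitions of arbitrary factors matter and the aligned positions no longer form a tree.

## References

[AC93] R. Amadio and L. Cardelli. Subtyping recursive types. *ACM TOPLAS* 15(4), 1993.

[CDE16] L. Ciobanu, V. Diekert, and M. Elder. Solution sets for equations over free groups are EDT0L languages. *International Journal of Algebra and Computation* 26(5), 2016.

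[DM17] S. Dolan and A. Mycroft. Polymorphism, subtyping, and type inference in MLsub. *POPL*, 2017.

[Dur98] F. Durand. A characterization of substitutive sequences using return words. *Discrete Mathematics* 179, 1998.

[HR97] F. Henglein and J. Rehof. The complexity of subtype entailment for simple types. *LICS*, 1997.

[HR98] F. Henglein and J. Rehof. Constraint automata and the complexity of recursive subtype entailment. *ICALP*, 1998.

[Jeż16] A. Jeż. Recompression: a simple and powerful technique for word equations. *Journal of the ACM* 63(1), 2016.

[KM22] P. Krogmeier and P. Madhusudan. Learning formulas in finite variable logics. *PACMPL* 6 (POPL), 2022.

[KM23] P. Krogmeier and P. Madhusudan. Languages with decidable learning: a meta-theorem. *PACMPL* 7 (OOPSLA1), 2023.

[KMP77] D. Knuth, J. Morris, and V. Pratt. Fast pattern matching in strings. *SIAM Journal on Computing* 6(2), 1977.

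[KPS95] D. Kozen, J. Palsberg, and M. Schwartzbach. Efficient recursive subtyping. *Mathematical Structures in Computer Science* 5(1), 1995.

[NO06] J. Nešetřil and P. Ossona de Mendez. Tree-depth, subgraph coloring and homomorphism bounds. *European Journal of Combinatorics* 27(6), 2006.

[NP99] J. Niehren and T. Priesnitz. Entailment of non-structural subtype constraints. *ASIAN*, 1999.

[NP03] J. Niehren and T. Priesnitz. Non-structural subtype entailment in automata theory. *Information and Computation* 186(2), 2003.

[Pot96] F. Pottier. Simplifying subtyping constraints. *ICFP*, 1996.

[PWO97] J. Palsberg, M. Wand, and P. O'Keefe. Type inference with non-structural subtyping. *Formal Aspects of Computing* 9, 1997.

[SAN+02] Z. Su, A. Aiken, J. Niehren, T. Priesnitz, and R. Treinen. The first-order theory of subtyping constraints. *POPL*, 2002.

[TLCA] TLCA List of Open Problems, Problem 16, submitted by J. Rehof.

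[TS96] V. Trifonov and S. Smith. Subtyping constrained types. *SAS*, 1996.
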